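\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{tikz-cd}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\fa{{\mathfrak a}}
\def\fp{{\mathfrak p}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\li}{li}

\title[Potential density of integral points]{Potential density of integral points\\ on complements of quartic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

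\begin{document}

\begin{abstract}
We prove that integral points are potentially dense on the complement of every smooth quartic hypersurface in $\bP^n$ over a number field, for $n\ge 9$, and on the complement of a general quartic in $\bP^8$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, $S$ a finite set of places containing the archimedean ones, and $X\subset\bP^n$ a hypersurface, given by a form $F$ with coefficients in the ring $\cO_S$ of $S$-integers. An {\em $S$-integral point} of $\bP^n\setminus X$ is a point represented by a vector
$$
x\in\cO_S^{n+1}\quad\text{with}\quad F(x)\in\cO_S^\times .
$$
Integral points are {\em potentially dense} if they become Zariski dense after a finite extension of $k$ and an enlargement of $S$.

For smooth $X$ of degree at least $n+2$, the Lang--Vojta conjecture predicts that this never happens. In the opposite range, the problems raised by Hassett and Tschinkel \cite{HT}, and Campana's conjectures \cite{Campana}, lead to:

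\begin{conj}
\label{conj:main}
Let $X\subset\bP^n$ be a smooth hypersurface of degree at most $n+1$. Then integral points on $\bP^n\setminus X$ are potentially dense.
\end{conj}

Complements of hyperplanes and of quadrics are homogeneous, and for them the conjecture is classical. Plane cubics and affine cubic surfaces were treated in \cite{Beukers95,Beukers99,HT}, by means of rational curves with two points at infinity. In higher dimensions there are also results for reducible divisors, such as unions of hyperplanes \cite{Levin}, or of hyperplanes and a quadric \cite{Teranishi}.

Quartics are much less understood. {\em Rational} points on smooth quartics of dimension at least three are potentially dense, by Harris--Tschinkel \cite{Harris-T}. That proof propagates points along elliptic curves, and Siegel's theorem rules this out for integral points. To our knowledge, the only tool that has applied to the complement of an arbitrary smooth quartic is the circle method. The theorem of Birch \cite{Birch}, extended to number fields by Skinner \cite{Skinner}, needs $49$ variables. Even for the homogeneous equation $F=0$ over $\bQ$, the best published bound known to us is $30$ variables \cite{MV}. We show that ten variables suffice for Conjecture~\ref{conj:main}.

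\begin{theo}
\label{thm:main}
Let $X\subset\bP^n$ be a smooth quartic hypersurface over a number field. Assume that either
\begin{itemize}
\item $n\ge 9$, or
\item $n=8$ and $X$ is general.
\end{itemize}
Then integral points on $\bP^n\setminus X$ are potentially dense.
\end{theo}

Here {\em general} means outside a proper Zariski closed subset of the space of quartics. The theorem is unconditional. It does not cover $3\le n\le 7$ or special quartics in $\bP^8$; see Remark~\ref{rema:seven}.

It follows that, for these $F$ and every $a\in k^\times$, the equation
$$
F(x_0,\ldots,x_n)=a
$$
has a potentially dense set of integral solutions. Indeed, it suffices to invert $a$, to adjoin fourth roots of generators of $\cO_S^\times$, and to rescale.

The proof also gives density over the ground field, once a suitable plane in $X$ is defined over it.

\begin{exam}
\label{exam:diag}
There is an integer $N\ge1$ such that the points $x\in\bZ[1/N]^{10}$ with
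$$
\sum_{j=0}^{9}(-1)^j\binom{9}{j}x_j^4\in\bZ[1/N]^\times
$$
are Zariski dense in $\bP^9$.
\end{exam}

We cover $\bP^n$ by lines that have triple contact with $X$ at points of a plane. Such lines go back to Segre's work on unirationality \cite{Segre}. Cheltsov and Tschinkel \cite{CT} use lines tangent to a branch divisor along a curve of low genus in a similar way, to dominate a sextic double solid by an elliptic fibration. In our case the fibers are copies of $\bG_m$, and the difficulty is to find even one integral point on a fiber. We turn this into a problem about primitive roots, which is accessible by the method of Gupta and Murty \cite{GM}.

In Section~\ref{sect:construct} we prove a criterion for density in terms of a plane in $X$. In Section~\ref{sect:ten} we find such a plane. Section~\ref{sect:roots} contains the sieve argument.

\section{The construction}
\label{sect:construct}

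Let $X=\{F=0\}\subset\bP(V)$ be a smooth quartic, with $V=k^{n+1}$ and $n\ge 8$. We use the same letter for a point and for a vector representing it. The symmetric $4$-linear form attached to $F$ is written multiplicatively: for example, $F(p^2zy)$ is its value at $(p,p,z,y)$, and $F(y^4)=F(y)$.

For $p\in X$, let $T_p$ be a complement to $p$ in the kernel of the linear form $F(p^3\,\cdot\,)$. For $y\in T_p$ we have
\begin{equation}
\label{eqn:taylor}
F(x_0p+y)=6x_0^2\,q(y)+4x_0\,c(y)+F(y),
\end{equation}
where $q(y)=F(p^2y^2)$ and $c(y)=F(py^3)$. Put
$$
Z_p=\{q=c=0\}\ \subset\ Q_p=\{q=0\}\ \subset\ \bP(T_p)=\bP^{n-2}.
$$
A point of $Q_p\setminus Z_p$ corresponds to a line that meets $X$ at $p$ with multiplicity three, and at one further point. Letting $p$ vary in a plane $\Pi\subset X$, we obtain a diagram
$$
\begin{tikzcd}
\mathcal T \arrow[r] \arrow[d] & \bP^n\setminus X\\
\{(p,y)\,:\,p\in\Pi,\ y\in Q_p\setminus Z_p\} &
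\end{tikzcd}
$$
in which the vertical map has fibers $\bG_m$. By \eqref{eqn:taylor}, a fiber contains integral points if $F(y)$ is congruent to a unit modulo $4c(y)$. We will arrange that $c(y)$ is a prime modulo which the units fill all nonzero residue classes. Such primes are supplied by the following statement, proved in Section~\ref{sect:roots}.

\begin{prop}
\label{prop:roots}
Every number field $k$ has a finite set of places $S_0$ with the following property. Let $S\supset S_0$ be finite, let $R=\cO_S$, and let $\alpha,\beta\in R$ satisfy $\alpha\ne0$ and $\alpha R+\beta R=R$. Then infinitely many prime ideals of $R$ have a generator $\pi\in\beta+\alpha R$ such that
$$
R^\times\to(R/\pi R)^\times
$$
is surjective.
\end{prop}

To apply it, we need lines in $Q_p$ along which $c$ is essentially linear. These are the lines tangent to $Z_p$, which also appear in Enriques' parametrization of intersections of a quadric and a cubic \cite{Enriques}. Let $z\in Z_p$ be a point at which the differentials of $q$ and $c$ are independent. Let $M_z$ be a complement to $z$ in
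$$
\{y\in T_p\,:\,F(p^2zy)=F(pz^2y)=0\},
$$
so that $\dim M_z=n-4$. For $y\in M_z$ we have
\begin{equation}
\label{eqn:tangent}
q(tz+sy)=s^2q(y),\qquad c(tz+sy)=s^2\bigl(\alpha(y)t+\beta(y)s\bigr),
\end{equation}
where $\alpha(y)=3F(pzy^2)$ and $\beta(y)=F(py^3)$. Put
$$
\Delta_z=\{q=\alpha=\beta=0\}\ \subset\ B_z=\{q=0\}\ \subset\ \bP(M_z).
$$
Thus $B_z$ parametrizes the lines in $Q_p$ that are tangent to $Z_p$ at $z$, and $\Delta_z$ those contained in $Z_p$. If $Q_p$ is smooth, then $M_z$ is a hyperplane in the nondegenerate quadratic space $z^\perp/z$. Hence
\begin{equation}
\label{eqn:rank}
\operatorname{rank}(q|_{M_z})\ge n-5\ge 3,
\end{equation}
and $B_z$ is geometrically integral.

Now let $\Pi=\bP(W)\subset X$ be a plane and $p\in\Pi$. Then $Z_p$ contains the line $\lambda_p=\bP(W\cap T_p)$. We call $p$ {\em ordinary} if, over an algebraic closure, $W$ has a basis $p,z,e$ such that the linear forms
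\begin{equation}
\label{eqn:five}
F(p^3\,\cdot\,),\quad F(p^2z\,\cdot\,),\quad F(pz^2\,\cdot\,),\quad F(p^2e\,\cdot\,),\quad F(pze\,\cdot\,)
\end{equation}
are independent. Their span depends only on the flag $\langle p\rangle\subset\langle p,z\rangle$, so we may take $z\in\lambda_p$ and $e\in M_z$. Independence then says that $dq$ and $dc$ are independent at $z$, and that $dq$ and $d\alpha$ are independent at the point $e\in\Delta_z$. All these definitions make sense in characteristic greater than $3$ as well.

\begin{theo}
\label{thm:crit}
Let $X\subset\bP^n$, $n\ge8$, be a smooth quartic over a number field $k$. Assume that $X$ contains a plane $\Pi$, defined over $k$, such that:
\begin{enumerate}
\item the points of $\Pi$ that are not ordinary lie in the union of a line and a finite set;
\item for general $p\in\Pi$, the schemes $Q_p$ and $Z_p$ are smooth, of dimensions $n-3$ and $n-4$;
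\item for general $p\in\Pi$ and general $z\in\lambda_p$, the locus $\Delta_z$ has codimension $3$ in $\bP(M_z)$.
\end{enumerate}
Then there is a finite set $S$ of places of $k$ such that the $S$-integral points of $\bP^n\setminus X$ are Zariski dense.
\end{theo}

We will use an elementary observation.

\begin{lemm}
\label{lemm:finite}
Let $\kappa$ be a field of odd characteristic with more than $7$ elements, and $B$ a quadric over $\kappa$ with a smooth $\kappa$-point $e$. Let $g$ be a form of degree at most $3$ that does not vanish identically on the geometric component of $B$ through $e$. Then $B$ has a smooth $\kappa$-point at which $g\ne0$.
\end{lemm}

\begin{proof}
Let $B=\{q=0\}$ and write $q(e+w)=l(w)+q(w)$, with $l\neq 0$ linear. If $q$ has rank at least $3$, then $y(w)=q(w)e-l(w)w$ is a dominant parametrization of $B$, and $y(w)$ is a smooth point whenever $l(w)\ne0$. The nonzero polynomial $g(y(w))\,l(w)$ has degree at most $7$, so it takes a nonzero value over $\kappa$. If $q$ has rank $2$, then $q=ll'$, and we argue in the same way with the polynomial $gl'$ on $\{l=0\}$.
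\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
\

\noindent
{\em Step 1. The choice of $S$ and $p$.}
Let $S$ contain $S_0$ and the places above $2,3,5,7$. Take it so large that $R=\cO_S$ is a principal ideal domain containing the coefficients of $F$. The plane $\Pi$ extends to a plane $\bP^2_R\subset\bP^n_R$. Its ordinary points form an open subscheme, being the image of an open subscheme of the flag scheme.

We may take the line in (1) to be defined over $k$, since it is unique unless there are only finitely many nonordinary points. Let $\bA^2_R$ be its complement, with coordinates $a,b$. After enlarging $S$, there are monic polynomials $g,h$ over $R$ such that the nonordinary locus of $\bA^2_R$ lies in $\{g(a)=h(b)=0\}$, and such that every residue field of $R$ has more than $\deg h$ elements. From now on $S$ is fixed.

For each $a\in R$ with $g(a)\ne0$, the Chinese remainder theorem gives infinitely many $b\in R$ with $h(b)$ prime to $g(a)$. Thus there is a Zariski dense set of $p\in\Pi(k)$ that are ordinary, have ordinary reduction at every $v\notin S$, and are general in the sense of (2) and (3). We fix such a point until Step 6, and drop it from the notation $Q_p$, $Z_p$, $\lambda_p$.

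We take the vector $p$ to be primitive. The linear form $F(p^3\,\cdot\,)$ is then primitive as well, so we may take $T_p$ to be spanned by an $R$-lattice complementary to $Rp$ in its kernel. This gives models of $Q$ and $Z$ over $R$. Let $S'\supset S$ be a finite set of places outside of which they reduce to smooth complete intersections.

For $v\notin S$, a line in $\bP(T_p)$ over $k_v$ is called {\em primitive at $v$} if its reduction is not contained in $\{c=0\}$. This is an open condition in the $v$-adic topology. We apply the same term to a point $y\in B_z$, meaning the line $\langle z,y\rangle$. Our aim is to find many tangent lines over $k$ that are primitive at all $v\notin S$.

\medskip
\noindent
{\em Step 2. Local conditions.}
Let $v\notin S'$ and $z\in Z(k_v)$. We claim that $B_z$ has a smooth $k_v$-point that is primitive at $v$. By \eqref{eqn:rank}, the reduction of $B_z$ has rank at least $3$, so it has a smooth point over the residue field. The forms $\alpha$ and $\beta$ do not both vanish identically on it. Otherwise, by \eqref{eqn:tangent}, the reduction of $Z$ would contain a quadric cone as a divisor. But it is a smooth complete intersection of dimension at least $4$, so the degree of every divisor is a multiple of $6$, by the Grothendieck--Lefschetz theorem. The claim now follows from Lemma~\ref{lemm:finite} and Hensel's lemma.

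For $v\in S'$, let $\Omega_v$ be the set of $z\in Z(k_v)$ such that
\begin{itemize}
\item[(a)] the scheme $\{q=\alpha=0\}\subset\bP(M_z)$ has a $k_v$-point at which $dq$ and $d\alpha$ are independent, and
\item[(b)] if $v\notin S$, then $B_z$ has a smooth $k_v$-point that is primitive at $v$.
\end{itemize}
By the implicit function theorem, $\Omega_v$ is open. Let $Z^\circ\subset Z$ be the Zariski open set where $\Delta_z$ has codimension $3$, and put
$$
\cA=\{z\in Z^\circ(k)\,:\,z\in\Omega_v\text{ for all }v\in S'\}.
$$

This set is nonempty. Indeed, let $z_1,e$ be a basis of the lattice in $W\cap T_p$, and consider $z=z_1+\tau e$ with $\tau\in R$. The maximal minors of the system \eqref{eqn:five} are polynomials in $\tau$ of degree at most $4$. For each $v\in S'\setminus S$, one of them is nonzero modulo $v$, because $p$ has ordinary reduction. The residue fields have at least $11$ elements. So there are infinitely many $\tau$ for which the forms \eqref{eqn:five} are independent over $k$ and modulo every $v\in S'\setminus S$. By (3), we may also assume that $z\in Z^\circ$. The point $e$ gives (a). Lemma~\ref{lemm:finite}, applied to the reduction of $e$ with $g=\alpha$, and Hensel's lemma give (b).

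For every $z\in\cA$, the quadric $B_z$ has smooth points over all completions of $k$. By the Hasse--Minkowski theorem it has a smooth $k$-point. Hence its smooth locus is rational over $k$ and satisfies weak approximation.

\medskip
\noindent
{\em Step 3. The set $\cA$ is Zariski dense in $Z$.}
For $z\in Z^\circ$, let $Y_z$ be the scheme-theoretic intersection of $Z$ with its embedded tangent space at $z$. In the coordinates $tz+y$ on this space, it is given by
$$
q(y)=\alpha(y)t+\beta(y)=0.
$$
The locus $Y_z\cap\{\alpha=0\}$ is the cone over $\Delta_z$. It has codimension $3$ in the tangent space, so it contains no component of $Y_z$. Its complement is isomorphic to $B_z\setminus\{\alpha=0\}$, via
$$
\phi(y)=\alpha(y)y-\beta(y)z.
$$
Thus $Y_z$ is an irreducible and generically reduced complete intersection. So it is integral.

Let $z\in\cA$ and $v\in S'$. The $k_v$-points of $\{q=\alpha=0\}$ near the point in (a) are Zariski dense in a component of this scheme, and that component is not contained in $\Delta_z$. Hence $B_z$ has a smooth $k_v$-point $y_v$ with
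$$
\alpha(y_v)=0,\qquad\beta(y_v)\ne0.
$$
The map $\phi$ is defined at $y_v$, and $\phi(y_v)=z\in\Omega_v$. By weak approximation, the points $y\in B_z(k)$ that are close to $y_v$ for all $v\in S'$ are Zariski dense in $B_z$. For these $y$ we have $\phi(y)\in\Omega_v$ for all $v\in S'$. Since $Y_z$ meets $Z^\circ$, at $z$, we conclude that $\cA\cap Y_z$ is dense in $Y_z$.

Let $A$ be the Zariski closure of $\cA$, and choose $z\in\cA$ in the smooth locus of $A$. As $Y_z$ is reduced, it is a subscheme of $A$. The Zariski tangent space of $Y_z$ at $z$ is that of $Z$. Therefore $\dim A=\dim Z$, and $A=Z$.

\medskip
\noindent
{\em Step 4. Primitive lines.}
Let $z\in\cA$. We show that the points of $B_z(k)$ that are primitive at all $v\notin S$ are Zariski dense. As in \cite{MR}, we use curves that miss a subset of codimension two.

Choose a smooth point $y_1\in B_z(k)\setminus\Delta_z$. It is primitive at all $v\notin S$ outside a finite set $T$. By Step 2 and weak approximation, the points $y_2\in B_z(k)$ that are primitive at all $v\in T$ are Zariski dense. A general plane in $\bP(M_z)$ through $y_1$ misses $\Delta_z$ and meets $B_z$ in a smooth conic. So for a general such $y_2$ and a general $y_3\in B_z(k)$, the points $y_1,y_2,y_3$ lie on a smooth conic $C\subset B_z\setminus\Delta_z$.

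Since $C$ misses $\Delta_z$, all points of $C(k_v)$ are primitive at $v$, for all but finitely many $v$. At each remaining $v\notin S$, either $y_1$ or $y_2$ is primitive. By weak approximation on $C\simeq\bP^1$, infinitely many points of $C(k)$ are primitive at all $v\notin S$. As $y_3$ varies, these conics cover a dense subset of $B_z$.

\medskip
\noindent
{\em Step 5. Integral points in planes.}
The form $F$ does not vanish identically on $Z$. Otherwise $F|_{T_p}\in(q,c)$, and by \eqref{eqn:taylor} we could write $F=l\,G_3+q\,G_2+c\,G_1$, with $l=F(p^3\,\cdot\,)$ and $\deg G_i=i$. Then $X$ would be singular at the common zeros of these six forms.

Let $z\in\cA$ with $F(z)\ne0$. Since $Y_z$ is irreducible and contains $z$, a general $y\in B_z$ satisfies $\alpha(y)\ne0$ and $F(\phi(y))\ne0$. Take such a $k$-point that is primitive at all $v\notin S$. Change the vectors $z,y$ so that they form an $R$-basis of the lattice in $\langle z,y\rangle$, with $z$ representing the same point as before. By \eqref{eqn:taylor} and \eqref{eqn:tangent},
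$$
F(x_0p+tz+y)=4x_0(\alpha t+\beta)+F(tz+y),
$$
where $\alpha,\beta\in R$ are coprime, $\alpha\ne0$, and $\gamma:=F(\alpha y-\beta z)\ne0$.

By Proposition~\ref{prop:roots}, there are infinitely many $t\in R$ such that $\pi=\alpha t+\beta$ is a prime not dividing $\gamma$, and $R^\times$ surjects onto $(R/\pi R)^\times$. Since
$$
\alpha^4F(tz+y)\equiv\gamma\pmod\pi,
$$
the element $F(tz+y)$ is invertible modulo $\pi$. The group $R^\times$ is infinite, so infinitely many units $u$ are congruent to $F(tz+y)$ modulo $\pi$. For each of them,
$$
x_0=\frac{u-F(tz+y)}{4\pi}\in R\qquad\text{and}\qquad F(x_0p+tz+y)=u.
$$
Thus $S$-integral points are Zariski dense in the plane $\langle p,z,y\rangle$.

\medskip
\noindent
{\em Step 6. Conclusion.}
Let $\Sigma\subset\bP^n$ be the Zariski closure of the set of $S$-integral points. The lines in $Q$ tangent to $Z$ form an irreducible family, since $Z$ is irreducible and the $B_z$ are irreducible quadrics of constant dimension. Their union contains the divisor $Z\subset Q$ and is larger than $Z$, so it equals $Q$. By Steps 3 and 4, the lines used in Step 5 are dense in this family. Hence $\Sigma$ contains the cone over $Q$ with vertex $p$, which is
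$$
C_p=\{x\in\bP^n\,:\,F(p^3x)=F(p^2x^2)=0\}.
$$
By Step 1, this holds for a dense set of $p\in\Pi$.

Consider $I=\{(p,x)\in\Pi\times\bP^n\,:\,x\in C_p\}$. It is cut out by two equations, so its components have dimension at least $n$. The fiber $C_p$ has dimension $n-2$, unless $q$ vanishes identically on $T_p$, in which case it has dimension $n-1$. The latter happens only where the differential of the Gauss map of $X$ is zero. That map is finite, so there are only finitely many such $p$. Thus every component of $I$ dominates $\Pi$, and $I$ is irreducible by (2). It follows that $\Sigma$ contains the image of $I$ in $\bP^n$. This image is all of $\bP^n$, since any two curves in $\Pi$ meet.
\end{proof}

\begin{rema}
\label{rema:seven}
For $n=7$, a quartic still contains a plane, but $B_z$ is a conic. It degenerates modulo primes that depend on $z$, and we cannot control its solubility at those primes. For $n\le6$, a general quartic contains no plane.
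\end{rema}

\section{Ten variables}
\label{sect:ten}

In this section we work over $\bar\bQ\subset\bC$. Theorem~\ref{thm:main} follows from Theorem~\ref{thm:crit} and the next result.

\begin{theo}
\label{thm:planes}
Let $X\subset\bP^n$ be a smooth quartic. If $n\ge9$, or if $n=8$ and $X$ is general, then $X$ contains a plane satisfying conditions {\rm (1)--(3)} of Theorem~\ref{thm:crit}.
\end{theo}

We use the following existence statement \cite[Th\'eor\`eme~2.1]{DM}: the common zero locus of forms of degrees $d_1,\ldots,d_s$ in $\bP^m$ contains an $r$-plane, provided that
\begin{equation}
\label{eqn:DM}
(r+1)(m-r)\ge\sum_i\binom{d_i+r}{r}\qquad\text{and}\qquad m\ge 2r+s.
\end{equation}

For a plane $\Pi=\bP(W)\subset X$, let $U\subset\Sym^3W^*$ be the span of the restrictions of the partial derivatives of $F$. Since $X$ is smooth, $U$ has no base points. Its annihilator is
$$
\cK=\{m\in\Sym^3W\,:\,F(m\,\cdot\,)=0\}.
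$$

\begin{lemm}
\label{lemm:ordinary}
If $p\in\Pi$ is not ordinary, then $\cK$ contains either a nonzero multiple of $p^2$ or two independent multiples of $p$. If $\dim U\ge7$, then $\Pi$ satisfies condition {\rm(1)}.
\end{lemm}

\begin{proof}
The forms \eqref{eqn:five} are dependent exactly when $\cK$ contains a nonzero element $pm$ with $m$ in the ideal $(p,z)$. Suppose that the space of multiples of $p$ in $\cK$ is zero, or is spanned by a single $pm$ with $p\nmid m$. In the first case every $z$ gives independent forms. In the second case, so does every $z$ that does not divide $m$ modulo $p$. This proves the first assertion.

Now let $\dim\cK\le3$. Let $D\subset\Pi$ be the closed set of those $p$ for which $\cK$ contains two independent multiples of $p$, and suppose that $D$ is infinite. Then $\dim\cK=3$, and there is a point $p_1\in D$ whose multiples in $\cK$ form a two-dimensional space $p_1\cdot\langle m_1,m_2\rangle$. Any two planes in $\cK$ meet, so every other $p\in D$ divides a member of the pencil of conics $\langle m_1,m_2\rangle$. Thus all members of this pencil are singular. Such a pencil has a fixed line or a common singular point. In both cases, the linear factors of its members lie on a line in $\bP(W)$, with at most one exception. So $D$ lies in the union of a line and a finite set.

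Finally, suppose that $\cK$ contains a nonzero multiple of $p^2$ for all $p$ on some curve. Locally on that curve we get an analytic family $g(t)=p(t)^2m(t)\in\cK$, which is nonconstant in $\bP(\cK)$. Then $g(t)$ and $g'(t)$ are multiples of $p(t)$, independent for general $t$. So the curve lies in $D$.
\end{proof}

\begin{lemm}
\label{lemm:seven}
If the normal bundle $N_{\Pi/X}$ is generated by global sections at a general point of $\Pi$, then $\dim U\ge7$.
\end{lemm}

\begin{proof}
Put $\rho=\dim U$. The bundle $N_{\Pi/X}$ is the kernel of the surjection $(V/W)\otimes\cO(1)\to\cO(4)$. Hence it has the direct summand
$$
N=\ker\bigl(U\otimes\cO(1)\to\cO(4)\bigr),
$$
of rank $\rho-1$, degree $\rho-4$, and Euler characteristic $3\rho-15$. Its sections are the linear syzygies among the cubics in $U$. By assumption, their values at a general point $p$ span the hyperplane $\{g\in U:g(p)=0\}$. Thus there is an exact sequence
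$$
0\to\cO^{\rho-1}\to N\to\cG\to0.
$$
The sheaf $\cG$ is zero or of pure dimension one, it has multiplicity $\rho-4$, and $\chi(\cG)=2\rho-14$. This excludes $\rho\le4$. Suppose that $\rho$ is $5$ or $6$. We claim that $\cG$, and hence $N$, has a quotient of one of two types:
\begin{itemize}
\item[(i)] $\cO_L(a)$, for a line $L$ and some $a\le-2$;
\item[(ii)] a line bundle of degree $-3$ on a smooth conic $C$, with $\rho=6$.
\end{itemize}

If $\rho=5$, then $\cG=\cO_L(-5)$. Let $\rho=6$, so that $\chi(\cG)=-2$. If the support of $\cG$ is a smooth conic, we get (ii). Otherwise let $L=\{x=0\}$ be a line in the support. If $x\cG=0$, then $\cG$ is a sum of two line bundles on $L$, of total degree $-4$, and we get (i). If $x\cG\ne0$, then restricting to $L$ and dividing by torsion gives an exact sequence
$$
0\to\cO_{L'}(b)\to\cG\to\cO_L(a)\to0,\qquad a+b=-4,
$$
where $L'$ is a line, possibly equal to $L$. Multiplication by $x$ is a nonzero map $\cG\to\cO_{L'}(b+1)$. Either $a\le-2$ or $b+1\le-2$, so we get (i) again.

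To exclude both types, let $\Gamma\simeq\bP^1$ be a line or a smooth conic, of degree $\epsilon$, and put $r=\dim U|_\Gamma$. Then
$$
N|_\Gamma=\cO_{\bP^1}(\epsilon)^{\rho-r}\oplus\bigoplus_{i=1}^{r-1}\cO_{\bP^1}(\epsilon-d_i),\qquad d_i\ge1,\quad\sum d_i=3\epsilon,
$$
where the $d_i$ are the degrees of the basic syzygies among the binary forms in $U|_\Gamma$.

In case (i), some $d_i$ equals $3$, so $r=2$. Thus $U=xU'\oplus\langle g_1,g_2\rangle$, where $x$ is the equation of $L$, the space $U'$ consists of conics and has dimension $\rho-2$, and $g_1,g_2$ are coprime on $L$. In a linear syzygy, the coefficients of $g_1,g_2$ must be $c_1x,c_2x$ with constants $c_i$, and then $c_1g_1+c_2g_2\in U'\cdot W^*$. For general $p$, the hyperplane $\{g(p)=0\}$ surjects onto $U/xU'$, so all pairs $(c_1,c_2)$ occur. Hence $U\subset U'\cdot W^*$, and $U'$ has no base points.

Therefore $U'$ contains a regular sequence of three conics. The quotient by such a sequence is Gorenstein, with Hilbert function $1,3,3,1$. So $U'\cdot W^*$ has dimension $9$ if $\dim U'=3$, and dimension $10$ if $\dim U'=4$. Accordingly, the space of linear syzygies of $U'$ has dimension $0$ or $2$. Then $h^0(N)=2$ for $\rho=5$, and $h^0(N)=4$ for $\rho=6$. This contradicts $h^0(N)\ge\rho-1$.

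In case (ii), some $d_i$ is at least $5$. Also $r\ge3$, since the cubics vanishing on $C$ form a space of dimension $3$. So $r=3$, the $d_i$ are $1$ and $5$, and
$$
N|_C=\cO_{\bP^1}(2)^3\oplus\cO_{\bP^1}(1)\oplus\cO_{\bP^1}(-3).
$$
A syzygy of degree one among binary forms involves only two of them. Hence all sections of $N|_C$ take values in a fixed subspace $U_1\subset U$ of dimension $5$. Linear forms are determined by their restrictions to $C$, so the same holds for all sections of $N$. This is impossible, because the hyperplane $\{g(p)=0\}$ varies with $p$.
\end{proof}

\begin{lemm}
\label{lemm:smooth}
For general $p\in X$, the schemes $Q_p$ and $Z_p$ are smooth, of dimensions $n-3$ and $n-4$.
\end{lemm}

\begin{proof}
The Gauss map is finite, so $q$ is nondegenerate for general $p$. Suppose that, for general $p$, the differentials $dq$ and $dc$ are dependent at some $z\in Z_p$. We may let $z$ depend analytically on $p$ in a small open subset of the affine cone over $X$. Put $a_i=F(p^{3-i}z^i\,\cdot\,)$. Then $a_0$ and $a_1$ are independent, and $a_2=\mu a_1+\nu a_0$ for some scalars $\mu,\nu$.

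Let $w$ be the derivative of $z$ in a direction $\xi\in\ker a_0$. Differentiating the identities $F(p^3z)=F(p^2z^2)=F(pz^3)=0$, we find
$$
a_0(w)=-3a_1(\xi),\qquad a_1(w)=-a_2(\xi),\qquad 3a_2(w)=-a_3(\xi).
$$
Hence $a_3(\xi)=3\mu a_2(\xi)+9\nu a_1(\xi)$. Taking $\xi=z$ gives $F(z)=0$, so the line $L=\langle p,z\rangle$ lies in $X$. It passes through a general point, so it is free \cite[II.3.11]{Kollar}, i.e., $H^1(N_{L/X}(-1))=0$. This means that $V\to H^0(\cO_L(3))$ is surjective, i.e., that $a_0,\ldots,a_3$ are independent. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
Let $n\ge9$. For each $p\in X$, the locus $\{q=c=F=0\}$ in $\bP(T_p)$ contains a line, by \eqref{eqn:DM}, since $2(n-3)\ge3+4+5$. Thus $X$ is covered by planes. Let $\Pi$ be a general member of an irreducible covering family. By generic smoothness, $N_{\Pi/X}$ is generated by global sections at a general point. Lemmas~\ref{lemm:seven} and \ref{lemm:ordinary} give condition (1). Since $\Pi$ passes through a general point of $X$, Lemma~\ref{lemm:smooth} gives (2).

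For $n\ge9$, condition (3) follows from (1) and (2). Indeed, let $p\in\Pi$ and $z\in\lambda_p$ be general. The forms \eqref{eqn:five} are independent, so $\alpha$ does not vanish identically on $B_z$. Hence the tangent section $Y_z$, defined as in Step 3, has codimension $2$ in $Z_p$ and degree $6$. Since $\dim Z_p\ge5$, the Lefschetz theorem shows that $H^4(Z_p(\bC),\bZ)$ is generated by the square of the hyperplane class. So every subvariety of codimension $2$ has degree divisible by $6$, and $Y_z$ is irreducible. If $\Delta_z$ had a component of codimension $2$ in $\bP(M_z)$, the cone over it would be a component of $Y_z$, in addition to the closure of $\phi(B_z)$. This proves (3).

Now let $n=8$. By \eqref{eqn:DM}, the irreducible variety of pairs $(X,\Pi)$ surjects onto the space of quartics. So it suffices to check (1)--(3) for a general quartic containing a fixed plane.

Here $\bP(\cK)$ is a general $\bP^3$ in $\bP(\Sym^3W)=\bP^9$. It misses the $4$-dimensional variety of cubics $p^2m$. For each $p\in\Pi$, containing two independent multiples of $p$ is a condition of codimension $4$ on $\cK$, and $4>\dim\Pi$. By Lemma~\ref{lemm:ordinary}, all points of $\Pi$ are ordinary.

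Fix $p\in\Pi$ and the tangent hyperplane at $p$. As $F$ varies, $q$ and $c$ range over all quadrics and cubics in $\bP^6$ containing $\lambda_p$. For a general pair, $Q_p$ is smooth, and $Z_p$ is smooth away from $\lambda_p$, by Bertini's theorem. Along $\lambda_p$, the normal derivatives of $q$ and $c$ form a general $2\times5$ matrix of binary forms, with rows of degrees $1$ and $2$. It has rank $2$ everywhere, which gives (2). Fix, in addition, $z\in\lambda_p$ and the tangent space to $Z_p$ at $z$. Then $q,\alpha,\beta$ range over all forms of degrees $2,2,3$ on $\bP(M_z)=\bP^3$ that vanish at $e$. General such forms have finitely many common zeros, which gives (3).
\end{proof}

\begin{rema}
The quartic in Example~\ref{exam:diag} contains the plane
$$
x_j=a+bj+cj^2,\qquad j=0,\ldots,9,
$$
because the ninth difference of a polynomial of degree $8$ is zero. The cubes of these ten linear forms in $a,b,c$ span a space of dimension $7$, so (1) holds. Any nine of their fourth powers are independent. So for general $p\in\Pi$, no nonempty proper subset of the numbers $w_j=(-1)^j\binom9jp_j^4$ has sum zero.

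In the coordinates $u_j=y_j/p_j$, taken modulo constant vectors, the tangent hyperplane and the forms $q$ and $c$ are given by $\sum w_ju_j^i$, for $i=1,2,3$. Since all $w_j$ are nonzero, $Q_p$ is smooth. At a point of $Z_p$ where the three differentials are dependent, the $u_j$ would take exactly two values, and this would force a vanishing subsum of the $w_j$. Thus (2) holds, and hence so does (3). Theorem~\ref{thm:crit} applies with $k=\bQ$.
\end{rema}

\section{Primitive roots}
\label{sect:roots}

It remains to prove Proposition~\ref{prop:roots}. Under the generalized Riemann hypothesis, results of this kind are due to Lenstra \cite{Lenstra}. The unconditional method is that of Gupta and Murty \cite{GM}, and it was applied to rings of $S$-integers in \cite{GMM}. We give a proof, since we need a set $S_0$ that does not depend on $\alpha$ and $\beta$.

Let $E$ be a number field, $L/E$ a finite abelian extension, and $\tau\in\Gal(L/E)$. Let $\cL$ be a finite set of rational primes that contains $2$ and all primes ramified in $L/\bQ$. Write $\pi_\tau(x;m)$ for the number of unramified primes $\fp$ of $E$ of degree one, with Frobenius element $\tau$, such that $N\fp\le x$ and $N\fp\equiv1\pmod m$. The Bombieri--Vinogradov theorem of Murty and Petersen \cite{MP} implies that, for every $A>0$,
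\begin{equation}
\label{eqn:BV}
\sum_{m}\left|\pi_\tau(x;m)-\frac{\li(x)}{[L:E]\,\varphi(m)}\right|\ll_{A,L}\frac{x}{(\log x)^A},
\end{equation}
where $m$ runs over the integers up to $x^{1/(3[E:\bQ])}$ with no prime factor in $\cL$. (Their theorem allows any exponent below $1/\max(2,[E:\bQ]-2)$. Primes of higher degree contribute $O(x^{5/6})$ to the sum.) What matters for us is that the exponent does not depend on $L$. Put
$$
P(y)=\prod_{\ell<y,\ \ell\notin\cL}\Bigl(1-\frac1{\ell-1}\Bigr),
$$
where $\ell$ denotes a rational prime.

\begin{lemm}
\label{lemm:sieve}
There is an absolute constant $0<\delta<1$ with the following property. Let $0<\theta\le\delta/[E:\bQ]$. Consider the primes $\fp$ counted by $\pi_\tau(x;1)$ for which $N\fp-1$ has no prime factor $\ell<x^\theta$ outside $\cL$. For large $x$, their number lies between
$$
\frac12\cdot\frac{\li(x)P(x^\theta)}{[L:E]}\qquad\text{and}\qquad2\cdot\frac{\li(x)P(x^\theta)}{[L:E]}.
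$$
\end{lemm}

\begin{proof}
Apply the fundamental lemma of the sieve \cite[Lemma~6.3]{IK} to the numbers $N\fp-1$, with level $x^{1/(3[E:\bQ])}$. The local densities are $1/(\ell-1)$ for $\ell\notin\cL$, and $0$ otherwise. They satisfy the condition for a sieve of dimension one, with an absolute constant. So the main term is $\li(x)P(x^\theta)/[L:E]$ times $1+O(\exp(-1/(3\delta)))$, with an absolute implied constant. The remainder is bounded by \eqref{eqn:BV}. It is negligible, since $P(x^\theta)\gg1/\log x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:roots}]
Put $\theta=\delta/[k:\bQ]$ and fix an integer $r\ge\max(5,1/\theta)$. Choose distinct rational primes $g_1,\ldots,g_r$ unramified in $k$. Let $S_0$ consist of the archimedean places and the places above these primes.

Let $S$, $\alpha$, $\beta$ be as in the statement. Adding $\alpha$ to $\beta$ if necessary, we may assume that $\beta\ne0$. Let $\fa$ be the ideal of $\cO_k$ that is prime to $S$ and satisfies $\fa R=\alpha R$. Let $H$ be the ray class field of $k$ modulo $\fa$, and $\sigma\in\Gal(H/k)$ the Artin symbol of the fractional ideal $\beta\cO_k$. A prime $\fp\nmid\fa$ with Frobenius element $\sigma$ lies in the ray class of $\beta\cO_k$. So it has a generator $\pi\in\beta+\alpha R$.

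Let $\cL$ consist of $2$, the $g_i$, and the primes ramified in $H/\bQ$. Lemma~\ref{lemm:sieve}, applied to $H/k$, $\sigma$ and $\theta$, gives a set of at least $M/2$ primes $\fp$, where
$$
M=\frac{\li(x)P(x^\theta)}{[H:k]}\gg\frac{x}{(\log x)^2}.
$$
We discard the finitely many that lie in $S$ or above $\cL$. For the others, let $i(\fp)$ be the index in $(\cO_k/\fp)^\times$ of the subgroup generated by the $g_i$. A prime factor of $i(\fp)$ divides $N\fp-1$, so it lies in $\cL$ or is at least $x^\theta$.

Suppose that $\ell\in\cL$ divides $i(\fp)$. Then $\fp$ splits completely in
$$
k_\ell=k(\zeta_\ell,g_1^{1/\ell},\ldots,g_r^{1/\ell}).
$$
Put $E=k(\zeta_\ell)$ and $L=Hk_\ell$. Then $L/E$ is abelian, $L/\bQ$ is unramified outside $\cL$, and $[E:\bQ]\le\ell\,[k:\bQ]$. There are $[E:k]$ primes of $E$ above $\fp$, all of degree one. Their Frobenius element in $\Gal(L/E)$ restricts to $\sigma$ on $H$ and to the identity on $k_\ell$, so it does not depend on $\fp$. By Lemma~\ref{lemm:sieve}, with exponent $\theta/\ell$, the number of such $\fp$ is at most
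$$
\frac{2\li(x)P(x^{\theta/\ell})}{[L:k]}.
$$

We have $[L:H]\ge\ell^r$. Indeed, the $g_i$ are unramified in $H/\bQ$. Order them so that $g_1=\ell$ if $\ell$ is among them. Then $g_i$ is unramified in $H(g_1^{1/\ell},\ldots,g_{i-1}^{1/\ell})$, so $T^\ell-g_i$ is an Eisenstein polynomial over this field. Moreover, $P(x^{\theta/\ell})\sim\ell\,P(x^\theta)$ as $x\to\infty$, by Mertens' theorem. Summing over the finite set $\cL$, we see that $i(\fp)$ has a prime factor in $\cL$ for at most
$$
(2+o(1))\,M\sum_{\ell}\ell^{1-r}\le\frac M4
$$
of our primes, once $x$ is large.

Next, suppose that $i(\fp)\ge x^\theta$. Then the $g_i$ generate a subgroup of order at most $y=x^{1-\theta}$. By the pigeonhole principle, the rational prime $N\fp$ divides the numerator of
$$
g_1^{a_1}\cdots g_r^{a_r}-1
$$
for some nonzero $(a_1,\ldots,a_r)\in\bZ^r$ with all $|a_i|\le y^{1/r}$. There are $O(y)$ such numerators. Each is nonzero and has $O(y^{1/r})$ prime factors. So the number of these $\fp$ is
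$$
O\bigl(y^{1+1/r}\bigr)=O\bigl(x^{1-\theta^2}\bigr)=o(M).
$$

Hence $i(\fp)=1$ for at least $M/5$ of our primes, when $x$ is large. The $g_i$ are units of $R$, and $M\to\infty$ as $x\to\infty$, so the proposition follows.
\end{proof}

\end{document}
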